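\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[The intrinsic radius of embedded minimal surfaces]{On the intrinsic radius of embedded minimal surfaces in 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the round 3-sphere, and in every closed 3-manifold of positive Ricci curvature, each point of a compact embedded minimal surface of genus $g$ with non-empty boundary lies within intrinsic distance $C(g+1)$ of the boundary. In any 3-manifold of bounded geometry, a complete embedded minimal surface without arbitrarily small handles accumulates only along complete stable minimal surfaces.
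\end{abstract}
\maketitle

\section{Introduction}

We study minimal surfaces which are embedded, but perhaps not properly, in a complete Riemannian 3-manifold $N$ of bounded geometry. Here \emph{embedded} means connected and injectively immersed. \emph{Bounded geometry} means that the injectivity radius of $N$ is positive and that the curvature and all its derivatives are bounded. Stable minimal surfaces are understood to be immersed and two-sided. We impose no bound on the curvature, area, injectivity radius or number of ends of our surfaces. The only restriction concerns their handles.

\begin{definition}
The genus of a surface is the largest number of disjoint simple closed curves with connected complement. A surface of genus zero is called planar. A complete surface $M\subset N$ is locally planar if for some $r>0$ all its intrinsic balls of radius $r$ are planar. The limit set $\lim(M)$ consists of the limits in $N$ of the divergent sequences of $M$.
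\end{definition}

Complete surfaces of finite genus are locally planar, and so are those of positive injectivity radius.

To control a non-compact surface in a compact space one has to compare intrinsic with extrinsic distances. Hauswirth, Kilian and Schmidt \cite{HKS} proved such a chord-arc bound for mean-convex Alexandrov embedded surfaces in $\Sp^3$, assuming bounds on their local geometry. For embedded minimal disks, Colding and Minicozzi \cite{CMCY} found a chord-arc bound without such assumptions. They deduced that complete embedded minimal surfaces of finite topology in $\R^3$ are proper, and Meeks, P\'erez and Ros \cite{MPR4} extended this to finite genus and countably many ends. In curved spaces, Meeks and Rosenberg \cite{MR} showed that the closure of a complete embedded minimal surface of positive injectivity radius is a lamination. Meeks and P\'erez \cite{MP} proved compactness for surfaces of finite genus with countably many ends in homogeneous 3-spheres of non-negative scalar curvature.

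These results rest on showing that small necks do not accumulate. We allow them to accumulate. Then the boundary of an intrinsic ball may lie anywhere in $N$, and the ball is no longer a barrier for the Plateau problem. We single out two configurations, tripods and spirals, and prove that they occur in a planar surface only near its boundary (Proposition~\ref{local}). The proof is an induction on the scale. If both are absent below some scale, then two pieces of surface which come close to each other continue to a complete stable surface (Proposition~\ref{pairs}), and every small neck produces two such pieces (Proposition~\ref{thin}). This makes least area barriers available again (Section~\ref{sec:walls}), and the barriers exclude both configurations at the next scale (Section~\ref{sec:exclusion}). The outcome is the following pair of results.

\smallskip
{\bf Theorem A.} {\it Let $N$ be a closed 3-manifold which contains no complete stable minimal surface, for instance one of positive Ricci curvature. There is a constant $C=C(N)$ such that every compact embedded minimal surface $\Sigma\subset N$ of genus $g$ with $\partial\Sigma\neq\emptyset$ satisfies
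\[
\dist_\Sigma(x,\partial\Sigma)\le C\,(g+1)\qquad\text{for all }x\in\Sigma .
\]}

{\bf Theorem B.} {\it Let $M$ be a complete, embedded, locally planar minimal surface in a 3-manifold $N$ of bounded geometry. Then through every point of $\lim(M)$ there passes a complete stable minimal surface contained in $\lim(M)$. In particular $\lim(M)$ is a minimal lamination, and $M$ is proper if $N$ contains no complete stable minimal surface.}
\smallskip

We combine these with the description of stable surfaces by Fischer-Colbrie and Schoen \cite{FCS}. In a closed 3-manifold of positive Ricci curvature, \emph{every complete embedded minimal surface of finite genus is compact}. More precisely, a non-compact one has arbitrarily small handles, and the genus of its intrinsic balls grows at least linearly in the radius. To our knowledge this is new already in the round $\Sp^3$. If $N$ has non-negative Ricci curvature, the leaves of $\lim(M)$ are totally geodesic. Thus a complete embedded locally planar minimal surface in $\R^3$ is unbounded, even when its genus is infinite. If $N$ is closed with positive scalar curvature, the leaves are spheres or projective planes.

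Theorem A is a Bonnet--Myers theorem for embedded minimal surfaces. It may be compared with the radius estimate of Meeks and Tinaglia \cite{MT} for disks of non-zero constant mean curvature in $\R^3$. Embeddedness cannot be weakened to Alexandrov embeddedness, as a cylinder covering the Clifford torus shows. Positive scalar curvature does not suffice either: there is such a metric on $\Sp^3$ with a complete embedded minimal plane whose closure is not a lamination, see \cite{CD,MP}.

The idea of continuing two nearby pieces to a stable surface comes from \cite{CMCY}. Least area barriers go back to Meeks and Yau \cite{MY}. Colding and Minicozzi \cite{CM5} used them to show that planar domains which are \emph{properly} embedded in large balls degenerate to planes with at most two punctures. The absence of tripods is our intrinsic substitute for that theorem.

\section{Limits of tame sequences}

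\subsection{The injectivity radius}
On a minimal surface $\Sigma\subset N$ we write $d$ for the distance and $D(x,r)$ for the balls. In $N$ we write $|p-q|$ and $B(p,r)$. The Gauss curvature of $\Sigma$ is bounded above in terms of $N$. Fix $r_N>0$ below the resulting bound for the conjugate radius, below the injectivity radius of $N$, and so small that the estimates of the next subsection apply. Put
\[
\ell(x)=\min\{2\,\mathrm{inj}_\Sigma(x),\,r_N\},
\]
where $\mathrm{inj}_\Sigma(x)\le d(x,\partial\Sigma)$. This function is 2-Lipschitz \cite{Xu}. If $\ell(x)<\min\{r_N,2d(x,\partial\Sigma)\}$, then $x$ is the base point of a simple geodesic loop of length $\ell(x)$. In a planar surface the complement of such a loop has two components, its \emph{sides}. When we rescale $N$, we rescale $r_N$ with it.

\subsection{Known results}
We use the following three facts.

{\bf(K1)} \emph{Chord-arc and one-sided curvature estimates for disks} (\cite[Proposition~1.1]{CMCY}, \cite[Corollary~0.4]{CM4}, and \cite{MR} for curved $N$). There is $b\in(0,1)$ with the following property. Let $\Sigma$ be embedded and $r\le\ell(x)/4$. Then the component of $\Sigma\cap\overline B(x,br)$ through $x$ is a compact disk in $D(x,r)$ with boundary on $\partial B(x,br)$. Suppose further that $\rho\le br$, and that some compact embedded minimal surface with boundary outside $B(x,\rho)$ misses $D(x,r)$ and meets $B(x,b^2\rho)$. Then $|A|\le1/(b\rho)$ on $D(x,b\rho)$.

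{\bf(K2)} \emph{Stable surfaces.} A stable minimal surface satisfies $|A|\le C/\min\{r_N,r\}$ at distance $r$ from its boundary \cite{Sch}. A stable minimal surface in $\R^3$ which is complete outside one point is flat \cite[Lemma~3.3]{MPR2}.

{\bf(K3)} \emph{The local picture on the scale of topology} (\cite[Theorem~1.1 and Proposition~4.20]{MPR3}, with the classification in \cite{MPR1}). Let $\Sigma_n$ be embedded minimal surfaces in the rescalings $t_nN$, where $t_n\to\infty$. Suppose $K_n\to\infty$, $\ell(x_n)=1$, and $D(x_n,K_n)$ is planar with $\ell\ge1-1/K_n$ on it. Then along a subsequence, for some $R_n\to\infty$, the components of $\Sigma_n\cap B(x_n,R_n)$ through $x_n$ converge in one of two ways. Either they converge smoothly with multiplicity one to a catenoid or a Riemann example, or they converge to the foliation of $\R^3$ by horizontal planes, with locally bounded curvature away from two vertical lines.

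In \cite{MPR3} the points $x_n$ are chosen on a single surface, and only the listed properties of them enter the proof. For sequences of surfaces see also \cite[Theorem~0.9]{CM5}.

\subsection{Tripods and spirals}
The small constants $\eps_0,\eta>0$ below depend only on $N$. They are fixed in Section~\ref{sec:exclusion}, and until then their values play no role.

\begin{definition}
Let $\sigma\le r_N/4$. A tripod of size $\sigma$ consists of points $x_1,x_2,x_3\in\Sigma$, paths $\alpha_1,\alpha_2,\alpha_3$ in $D(x_1,\sigma)$ and a number $\delta>0$. For each $k$ the path $\alpha_k$ joins the two points other than $x_k$ and misses $B(x_k,\delta)$, and
\[
\ell(x_k)\le\eta\,\delta^2/\sigma .
\]
A spiral of size $\sigma$ consists of a point $x\in\Sigma$ with $\ell(x)\le\eta\sigma$ and a subset of $\Sigma$ which, in normal coordinates centred at $x$, has the form
\[
\{(r\cos\theta,r\sin\theta,u(r,\theta))\mid\sigma\le r\le2\sigma,\ |\theta|\le2\pi\},
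\]
where $|u|/\sigma+|\nabla u|\le\eps_0$ and $u(r,\pi)\ne u(r,-\pi)$.
\end{definition}

A tripod has $\delta\le\sigma$. In a spiral, the point $x$ may be intrinsically far from the graph.

\subsection{Tame sequences}
All limits in $n$ are taken along a fixed non-principal ultrafilter, and statements about the $n$-th term are meant for almost all $n$. A statement which holds for each value of a parameter then also holds when the parameter tends to its limit slowly enough with $n$. We call this the diagonal argument.

The ambient spaces $N_n$ are either $N$ with a fixed base point, or $t_nN$ with $t_n\to\infty$ and arbitrary base points. We call the second case \emph{Euclidean}. There we use normal coordinates, the limit space is $\R^3$, and compact minimal surfaces in bounded regions have the convex hull property up to an error $o(1)$.

\begin{definition}
A sequence of compact or complete embedded minimal surfaces $\Sigma_n\subset N_n$ with subsets $G_n\subset\Sigma_n$ is tame if, for some $s>0$, the set $G_n$ contains no tripod and no spiral of size at most $s$, and $D(x,s)$ is planar for all $x\in G_n$.

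The depth of a point is its distance from $\partial\Sigma_n\cup(\Sigma_n\setminus G_n)$. A sequence of subsets of $\Sigma_n$ is admissible if it is bounded in $N_n$ and its least depth tends to infinity.
\end{definition}

Rescaling about an admissible sequence of points, by factors tending to infinity, gives a Euclidean sequence which is tame for every $s$.

Let $\Sigma_\infty$ be the set of admissible sequences $x=(x_n)$ of points, where sequences with $\lim d(x_n,x_n')=0$ are identified. It carries the complete metric $\lim d$, which may take the value $\infty$, the function $\ell$, and a map $\pi$ to the limit of the $N_n$. A point is \emph{thin} if $\ell(x)=0$ and \emph{thick} otherwise. It is \emph{regular} if $|A|$ is uniformly bounded on $D(x_n,r)$ for some $r>0$. Regular points are thick, and they form a surface which $\pi$ immerses minimally. Its components are the \emph{leaves}. A compact subdomain of a leaf is a smooth limit of subdomains of $\Sigma_n$, which we call its lifts. Since the $\Sigma_n$ are embedded, images of leaves never cross transversally.

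In the Euclidean case, a \emph{sheet} is a leaf which $\pi$ maps bijectively onto a plane minus a discrete set of \emph{punctures}. The point of $\Sigma_\infty$ at a puncture is thin. Otherwise the lifts of a small circle around it would bound disks, with $\int|A|^2\to0$ by Gauss--Bonnet, and the point would be regular by \cite{CS}. So a sheet is a component of the thick set.

We also note that in the Euclidean case neither side of an admissible geodesic loop in a planar surface has bounded diameter. Such a side would be a disk of bounded area and of curvature at most $o(1)$, contradicting Gauss--Bonnet.

\subsection{Isolated singularities}
A \emph{boundary point} of a surface $L$ is a point of its metric completion which is not in $L$.

\begin{lemma}\label{cone}
Let $q$ be a boundary point of a stable minimal surface $L$, and suppose that all boundary points near $q$ have the same image $p$. Let $r(z)$ be the distance from $z\in L$ to the boundary points. As $z\to q$, the surfaces $L$, based at $z$ and rescaled by $1/r(z)$, subconverge away from $p$ to a covering of a plane punctured at $p$, and $|z-p|/r(z)\to1$.

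If the ambient space is $\R^3$, then $L$ does not lie in an open half-space with $p$ on its boundary.
\end{lemma}
\begin{proof}
By (K2) the rescaled surfaces subconverge to a stable surface which is complete outside $p$, and hence flat. A shortest path from $z$ to the boundary has length one and ends at $p$. It converges to a segment, which proves the first assertion.

Suppose $x_3>0$ on $L$ and $x_3(p)=0$. Positive harmonic functions on a covering of the punctured plane are constant. By Harnack's inequality we therefore have $r|\nabla\log x_3|\to0$ near the boundary. Along a shortest path to the boundary this gives $x_3\ge c\sqrt r$ with $c>0$, whereas $x_3\le r$.
\end{proof}

\section{Sheets and a chord-arc bound}

Throughout this section $\Sigma_n$ is a tame sequence.

\begin{proposition}\label{pairs}
Let $y\ne y'$ be thick points with $\pi(y)=\pi(y')$. Then both are regular. Suppose that one of the following holds:

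{\rm(a)} $d(y,y')=\infty$;

{\rm(b)} the $\Sigma_n$ are planar, and $y_n,y_n'$ lie on opposite sides of geodesic loops whose lengths tend to zero;

{\rm(c)} the sequence is Euclidean and $y'$ lies on a sheet;

{\rm(d)} every thick point of $\Sigma_\infty$ is regular.

\noindent Then a complete stable minimal surface passes through $\pi(y)$ and lies in the closure of the image of the leaf of $y$.

In the Euclidean case $y$ and $y'$ lie on sheets over the same plane. The distance between their lifts, normalised at $y$, converges to a positive harmonic function on this plane minus the punctures of both sheets.
\end{proposition}
\begin{proof}
Small intrinsic balls about $y_n$ and $y_n'$ are disjoint, so (K1) shows that $y$ and $y'$ are regular. By the maximum principle their leaves have locally the same image. Hence the pairs of distinct thick points with equal image form a minimally immersed surface. Let $\cD$ be its component through $(y,y')$. Over a compact subdomain of $\cD$, the lift of the second coordinate is a normal graph over the lift of the first, and the two never meet. By Harnack's inequality the normalised graph functions converge to a positive Jacobi field. So $\cD$ is two-sided and stable.

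A boundary point of $\cD$ determines a pair $(z,z')$ in $\Sigma_\infty$ with equal images. Either one of $z,z'$ is thin, or $z=z'$ is thick and not regular. Each of (a)--(d) rules out the second alternative. For (b), note that paths in $\cD$ are thick and so do not cross the loops.

In a ball of radius $s/10$ in the completion of $\cD$, the boundary points have at most four different images. Otherwise three of them, with distinct images $p_1,p_2,p_3$, are thin in the same coordinate. Join these to a common point of $\cD$ by paths of length less than $s/5$. After a perturbation the paths meet the preimages of the $p_k$ only at their ends. Concatenate them in pairs and lift this coordinate to $\Sigma_n$. For small $\delta$ we obtain a tripod of size $s$, contrary to tameness.

So Lemma~\ref{cone} applies at each boundary point $q$, with image $p$ say. Through every point of $\cD$ close to $q$ there passes an almost flat multivalued graph over an annulus centred at $p$. A thin point lies over $p$ and there are no spirals. Hence the lifts of both coordinates close up after one turn. A neighbourhood of $q$ in $\cD$ is thus a punctured disk made of almost flat annuli, one for each dyadic scale. It is conformally a punctured disk, of finite area and density one. The immersion therefore extends smoothly across $q$, without branching. Points have zero capacity, so the completion of $\cD$ is a complete stable minimal surface.

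In the Euclidean case this surface is a plane, and $\cD$ is this plane minus a discrete set. The remaining assertions follow.
\end{proof}

The argument with tripods also shows that a sheet has at most two punctures in any disk of radius $s/10$. We deduce a chord-arc bound for the thick part.

\begin{lemma}\label{chordarc}
Let the sequence be Euclidean, $C_n$ admissible and $R,\lambda>0$. There is $\Lambda$ such that every path in $\Sigma_n\cap B(0,R)$ which starts in $C_n$, and on which $\ell\ge\lambda$, stays within intrinsic distance $\Lambda$ of its starting point.
\end{lemma}
\begin{proof}
Otherwise there are admissible such paths whose diameters tend to infinity. By the pigeonhole principle they contain points $y_n,y_n'$ with $d(y_n,y_n')\to\infty$ and $|y_n-y_n'|\to0$. By Proposition~\ref{pairs}(a), $y$ lies on a sheet. Lift the part of the sheet in $B(0,2R)$, with small disks about the punctures removed. On the boundary of the lift we are outside $B(0,R)$ or have $\ell<\lambda$. So the path cannot leave the lift, which has bounded diameter. This is a contradiction.
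\end{proof}

Next we show that every thin point gives rise to a pair as in Proposition~\ref{pairs}. The sets $U_n$ are needed only in Section~\ref{sec:exclusion} and may be empty.

\begin{proposition}\label{thin}
Let $x$ be thin and let $r_n\le1$ satisfy $\ell(x_n)/r_n\to0$. Let $U_n$ be a union of at most two disjoint balls of radius $r_n$, at distance at least $r_n/2$ from $x_n$. Then there are simple geodesic loops $\gamma_n$ of length at most $\ell(x_n)$, with $d(x_n,\gamma_n)=o(r_n)$, which have the following property.

For every $c>0$ there are thick points $y\ne y'$ with $\pi(y)=\pi(y')\notin\lim U_n$. The points $y_n,y_n'$ are joined to $\gamma_n$ by paths of length at most $c$, which miss $U_n$ and lie on opposite sides of $\gamma_n$ in $D(x_n,s)$.
\end{proposition}
\begin{proof}
Choose $K_n\to\infty$ with $K_n^2\ell(x_n)=o(r_n)$. Starting at $z=x_n$, move to a point of $D(z,K_n\ell(z))$ at which $\ell<(1-1/K_n)\ell(z)$, and repeat as long as possible. The process stops at a point $z_n$ with $d(x_n,z_n)\le K_n^2\ell(x_n)$. Let $\gamma_n$ be the geodesic loop of length $\ell(z_n)$ at $z_n$.

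A \emph{pair of scale $\rho$} consists of two points at which $\ell\ge\rho$ and whose distance from $U_n$ is at least $\rho$. We require that they are joined to $\gamma_n$, on opposite sides and outside $U_n$, by paths of length at most $10\rho$. Let $g_n(\rho)$ be the infimum of $|y-y'|/\rho$ over such pairs.

\smallskip
\noindent{\it Claim.} There are $\rho_n$ with $\ell(z_n)=o(\rho_n)$, $\rho_n=o(r_n)$ and $g_n(\rho_n)\to0$.

Rescale so that $\ell(z_n)=1$, put $z_n$ at the origin and apply (K3) to any subsequence. Suppose the limit is a catenoid or a Riemann example. Each side of the limit loop is non-compact, so it contains a planar or catenoidal end. These ends are graphs of at most logarithmic growth over the same plane. They contain pairs of scale $\rho$ at distance $O(\log\rho)$ for all large $\rho$.

Suppose the limit is a foliation. By Lemma~\ref{chordarc} each side of $\gamma_n$ reaches $\partial B(0,3)$ within bounded distance. By (K1) and the convex hull property it contains a nearby point away from the two lines. From there we continue almost horizontally, avoiding the lines and $B(0,2)$, to a fixed vertical line at distance $3\rho$ from the origin. For large $\rho$ this gives a pair of scale $\rho$ whose distance is bounded independently of $\rho$. The diagonal argument now proves the claim.
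\smallskip

We may assume $c\le s/10$. Choose $\rho_n^*\in[\rho_n,c/10]$ and a pair $y_n,y_n'$ of this scale for which $|y_n-y_n'|/\rho_n^*$ is at most twice the infimum $m_n$ of $g_n$ on $[\rho_n,c/10]$. We have $m_n>0$ by compactness, and $m_n\to0$. If $\lim\rho_n^*>0$, this pair proves the proposition.

Suppose $\rho_n^*\to0$. Restrict to a compact planar domain containing $D(x_n,s/2)$ and rescale so that $\rho_n^*=1$. By Proposition~\ref{pairs}(b), $y$ and $y'$ lie on sheets. The rescaled sequence is tame for every $s$, so these have at most four punctures altogether. A positive harmonic function on a finitely punctured plane grows at most logarithmically. The limit of $U_n$ consists of at most two balls or points. So for large $\Lambda$ we can move along both sheets, by paths of length at most $4\Lambda$ which avoid $U_n$ and the punctures, to a pair of scale $\Lambda$ at distance at most $C\log\Lambda\,|y_n-y_n'|$. Then $g_n(\Lambda\rho_n^*)\le2C\Lambda^{-1}\log\Lambda\;m_n$. For large $\Lambda$ this contradicts the definition of $m_n$.
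\end{proof}

\emph{From here to the end of Section~\ref{sec:exclusion}, and in the appendix, the sequence is tame and Euclidean, and the $\Sigma_n$ are compact and planar.} Let $\cP\subset\R^3$ be the union of the planes of all sheets. These planes are parallel. We call the components of $\R^3\setminus\cP$ \emph{slabs}; a slab may be a half-space or all of $\R^3$.

\begin{lemma}\label{planes}
The set $\cP$ is closed and contains the images of all thin points. A thick point with image in $\cP$ lies on a sheet.
\end{lemma}
\begin{proof}
The punctures of all sheets are uniformly locally finite. By the diagonal argument a limit of planes of sheets is therefore the plane of a sheet. Propositions~\ref{thin} and~\ref{pairs}(b) give sheets arbitrarily close to any thin point.

Let $y$ be thick, with image in the plane $P$ of a sheet $T$. If $\pi(y)$ is not a puncture, then $y\in T$ or Proposition~\ref{pairs}(c) applies. Otherwise take a small disk about $y_n$ as in (K1). Its boundary is connected, so by the convex hull property the limit of this boundary meets $P$, and it does so at a point which is not a puncture. The corresponding thick point lies on a sheet. A lift of that sheet, with small disks about the punctures removed, has only thin points near its boundary. So it contains the whole disk, and $y$ lies on the sheet.
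\end{proof}

\section{Walls}\label{sec:walls}

Inside a slab we can solve Plateau problems as if the surfaces were proper. The proof of the next lemma is postponed to the appendix.

\begin{lemma}\label{plateau}
Let $\Omega$ be a slab and $C_n$ admissible. Let $\gamma_n$ be simple geodesic loops of depth tending to infinity, with sides $X$ and $Y$. Assume that they lie in $C_n$ and converge into $\Omega$, or that their lengths tend to zero, or that they diverge in $\R^3$. Then there are a discrete set $Z\subset\partial\Omega$, compact surfaces $Q_n\subset\Sigma_n$, closed sets $\Gamma_n$ and sets $V_n$ with the following properties.

{\rm(i)} Away from $Z$ and $\lim\gamma_n$, the set $\Gamma_n$ is an embedded stable minimal surface. Its limit lies in $\overline\Omega$. Each leaf of the limit which meets $\Omega$ lies in $\Omega$ and is complete outside $\lim\gamma_n$.

{\rm(ii)} Within any compact subset of $\Omega$ the following holds for almost all $n$. The surface $Q_n$ contains $C_n$, and each component of $Q_n\setminus\gamma_n$ lies in $\Gamma_n$ or misses it. The set $V_n$ contains $X\cap Q_n$ and misses $Y\cap Q_n$. A path which starts in $V_n$ stays there until it meets $\Gamma_n\cup\gamma_n$. If it first does so at $w\notin\gamma_n$, then any compact connected piece of $\Gamma_n\setminus\gamma_n$ through $w$ lies in $V_n$, or can be pushed into $V_n$ by an arbitrarily small normal displacement.

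{\rm(iii)} Given up to three such loops with pairwise disjoint sides $X$, we can use the same $Q_n$ for all of them and make the sets $V_n$ pairwise disjoint.
\end{lemma}

We use this in two ways. The first produces an almost flat annulus near a loop.

\begin{lemma}\label{wall}
For each small $\eps>0$ there is $K=K(\eps)$ with the following property. Let $\gamma_n$ be admissible simple geodesic loops at $x_n$, of length at most $\lambda$ and with sides $X,Y$. Suppose that no admissible path in $\overline B(x_n,2K\lambda)$ joins $x$ to a thin point. Let $C_n$ be admissible and $R>K\lambda$.

Then there is an annulus $W_n$, the wall, which meets each sphere $\partial B(x_n,r)$ with $K\lambda\le r\le R$ in a closed curve that is $\eps$-close in $C^1$ to a great circle, after scaling by $1/r$. It is joined to $\gamma_n$ by a path in $\overline B(x_n,K\lambda)$. Wall and path stay at a positive distance from $\cP$ and miss $Y\cap C_n$. For up to three loops with pairwise disjoint sides $X$, the walls with their paths are pairwise disjoint.
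\end{lemma}
\begin{proof}
Consider the component of $\Sigma_n\cap\overline B(x_n,2K\lambda)$ through $x_n$. By the hypothesis, Lemma~\ref{chordarc} and the diagonal argument, $\ell$ is bounded below on it and its diameter is bounded. It cannot lie in a sheet, because it contains a geodesic loop. By Lemma~\ref{planes} it stays in a compact subset of a slab $\Omega$. Add it to $C_n$ and apply Lemma~\ref{plateau}.

Both $X$ and $Y$ reach $\partial B(x_n,2\lambda)$ within this component. The intersection of this sphere with $\Omega$ is connected, so it contains an arc from $X$ to $Y$. Let $w_n$ be the first point of $\Gamma_n$ on the arc, and let $L\subset\Omega$ be the limit leaf through $w=\lim w_n$. Outside $B(x,3\lambda/2)$ the leaf is complete with bounded curvature. By the maximum principle for the distance from $x$, the component of this part of $L$ through $w$ is unbounded.

By (K2) and compactness there is $K_0=K_0(\eps)$ with the following property. Let $z$ lie on a leaf in $\Omega$, with $r=|z-x|\ge K_0\lambda$. Then the leaf through $z$ is, between the radii $\eps^2r$ and $\eps^{-2}r$, a possibly multivalued graph over a plane, with $C^2$-norm at most $\eps^2$ at scale $r$. Follow $L$ from $w$ to the radius $K_0\lambda$, and then along this graph to the radius $K\lambda$, where $K=10K_0/\eps$. There it meets the sphere in a possibly multivalued curve close to a great circle. If this holds at radius $r$, then the approximating plane passes close to $x$, and so it holds at radius $2r$ with a smaller error. Hence it holds for all $r\ge K\lambda$.

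To see that the curves close up after one turn, take a sphere of radius $r>R$ which misses $Z$, and follow the corresponding curve of $\Gamma_n$ on it. All leaves which the curve meets are almost flat and do not cross $L$, so the curve remains a graph over the same great circle. It cannot drift away from this circle, since a leaf in $\Omega$ whose approximating plane stays away from $x$ is single-valued, and the curve would close up there. As $\Gamma_n$ is compact, the curve is closed. Being embedded, it closes after one turn. The same then holds at all smaller radii down to $K\lambda$.

We have found an annulus in $\Gamma_n$. It is joined to $\gamma_n$ along $X$, the arc and $\Gamma_n$. By Lemma~\ref{plateau}(ii) we may push the annulus and this path into $V_n$. Disjointness follows from Lemma~\ref{plateau}(iii) for loops in the same slab, and is clear for loops in different slabs.
\end{proof}

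The second use shows that a neck cannot pass through a hole in a sheet. A \emph{ring} of size $\rho$ is a closed curve in $\Sigma_n$ of the following kind, with a marked point on it. Some subset of $\Sigma_n$ is the graph of a function $u$ over a flat annulus with radii $\rho/2$ and $2\rho$, where $|u|/\rho+|\nabla u|\le1/10$, and the curve lies over the circle of radius $\rho$. Intersection numbers are counted modulo~$2$.

\begin{lemma}\label{linking}
Let $\gamma_n$ be admissible simple geodesic loops with sides $X,Y$. Let $c_0\subset X$ be admissible rings of fixed size $\rho_0$, centred at $q$. Let $\beta_n\subset Y$ be an admissible union of paths with end points outside $B(q,20\rho_0)$, which has odd intersection with a disk spanning $c_0$ in this ball. Then the distance from $\beta_n$ to $\gamma_n$ in $N_n$ is $O(\mathrm{length}\,\gamma_n)$.
\end{lemma}
\begin{proof}
Consider the rings in $X$ which are linked with $\beta_n$ in this sense, whose size is $\rho\le\rho_0$, and whose marked point is within intrinsic distance $10(\rho_0-\rho)$ of that of $c_0$. For fixed $n$ a very small ring bounds a disk in $X$, so the sizes have a positive infimum. Choose a ring $c$ whose size is at most twice the infimum, and rescale so that it has size one. The set $\beta_n$ passes through the convex hull of $c$. So we are done if $\gamma_n$ stays at bounded distance from $c$ in $\R^3$ and its length does not tend to zero. Assume therefore that $\gamma_n$ diverges or has length tending to zero.

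Suppose that $c$ converges to a curve on a sheet. The lifts of this sheet miss $\gamma_n$, so they lie in $X$. In them, $c$ is homologous to a sum of arbitrarily small rings about the punctures which it encloses. One of these is linked with $\beta_n$, and its marked point is within distance $3$ of that of $c$. This contradicts the choice of $c$.

By Lemma~\ref{planes}, $c$ therefore converges into a slab $\Omega$, and so does its convex hull. Apply Lemma~\ref{plateau}, where $C_n$ consists of $c$ and a bounded part of $\beta_n$ containing all its points near this hull. The limit of $\gamma_n$ misses $\Omega$. So all limit leaves in $\Omega$ are complete and stable, and hence are parallel planes. Near the convex hull of $c$, the surface $\Gamma_n$ thus consists of disjoint graphs close to these planes.

If $c$ meets one of the graphs, it bounds a disk in that graph, and the disk lies in $X$. Otherwise $c$ lies strictly between two consecutive graphs, or on one side of all of them. Moving the points of the cone over $c$ by $o(1)$, perpendicularly to the planes, we obtain a disk which spans $c$ and misses $\Gamma_n$. This disk lies in $V_n$. In both cases $c$ bounds a disk which misses $\beta_n$, a contradiction.
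\end{proof}

\section{Exclusion of tripods and spirals}\label{sec:exclusion}

Put $K=K(1/100)$ and $\eta_0=1/(10K)$.

\begin{proposition}\label{notripod}
There are no admissible points $x_1,x_2,x_3$, admissible paths $\alpha_1,\alpha_2,\alpha_3$ and numbers $\delta=\delta_n\le1$ with the following properties. Each $\alpha_k$ joins the two points other than $x_k$ and misses $B(x_k,\delta)$. Moreover, either $\ell(x_k)/\delta\to0$ for all $k$, or $\delta$ is constant and $\ell(x_k)\le\eta_0\delta$ for all $k$.
\end{proposition}
\begin{proof}
Suppose they exist, and put $\lambda=\eta_0\delta$, so that $2K\lambda=\delta/5$. We attach a loop $\gamma_k$ to each $x_k$, and distinguish two types.
\begin{enumerate}
\item[\bf(A)] We have $\ell(x_k)/\delta\to0$, or $\delta$ is constant and an admissible path in $\overline B(x_k,\delta/5)$ joins $x_k$ to a thin point. Apply Proposition~\ref{thin} at $x_k$, or at this thin point, with $U_n$ the union of the balls $B(x_j,\delta/2)$ for $j\ne k$. We obtain a loop $\gamma_k$ of length $o(\delta)$.
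\item[\bf(B)] Otherwise $\delta$ is constant, and we let $\gamma_k$ be the geodesic loop of length $\ell(x_k)$ at $x_k$. It satisfies the hypothesis of Lemma~\ref{wall}.
\end{enumerate}
In both cases $\gamma_k$ lies in $B(x_k,\delta/4)$ and is joined to $x_k$ there. We extend the paths accordingly, so that $\alpha_k$ joins the two loops other than $\gamma_k$ and misses $B(x_k,\delta/2)$. These two loops then lie on the same side $Y_k$ of $\gamma_k$. The opposite sides $X_1,X_2,X_3$ are pairwise disjoint, and $X_j\subset Y_k$ for $j\ne k$.

For type (A), Propositions~\ref{thin} and~\ref{pairs}(b) give a sheet $T_k$ whose lifts lie in $X_k$. They are joined to $\gamma_k$ by a path in $X_k$ which misses the other two balls $B(x_j,\delta/2)$. For type (B), Lemma~\ref{wall} gives a wall $W_k$, where we let $C_n$ contain all loops and paths chosen so far.

Take a large sphere $S=\partial B(0,R)$ which contains no puncture of the sheets, and choose the walls large enough to cross it. The three sheets or walls meet $S$ in three disjoint curves which are $C^1$-close to great circles. One of these separates the other two. Say it is the second.

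Define a path $\beta$ in $\overline B(0,R)$ from the first curve to the third. It runs along $T_1$ or $W_1$ and the connecting path to $\gamma_1$, then along $\gamma_1$, $\alpha_2$ and $\gamma_3$, and finally out along $T_3$ or $W_3$. We can choose its parts on sheets to miss $B(x_2,\delta/2)$, since a plane minus two disjoint disks is connected. We can choose its parts on walls to miss $\overline B(x_2,K\lambda)$, since $K\lambda=\delta/10$ and the walls meet the spheres about their centres in almost great circles. The remaining parts miss $B(x_2,\delta/2)$.

Suppose $\gamma_2$ has type (B). Close the inner boundary of $W_2$ by a disk in $\overline B(x_2,K\lambda)$. We obtain a surface bounded by the second curve, which $\beta$ has to meet. But $\beta$ misses both $W_2$ and this ball.

Suppose $\gamma_2$ has type (A). The walls and their connecting paths stay away from the plane of $T_2$. The rest $\beta'$ of $\beta$ lies in $Y_2$ and misses $B(x_2,\delta/2)$. So $\beta$ misses the lift of $T_2\cap\overline B(0,R)$ with small disks about the punctures removed. It must then be linked with one of the small rings bounding this lift, and near that ring $\beta=\beta'$. By Lemma~\ref{linking}, $\beta'$ comes within $o(\delta)$ of $\gamma_2\subset B(x_2,\delta/4)$. This is again a contradiction.
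\end{proof}

We now fix the constants. Put $\lambda_0=\eta_0/10$, which we may assume to be less than $1/100$. Choose $\eps_0$ very small compared with $b$ and $\lambda_0$, as required in the next proof. Then choose $\eta\le\eta_0/4$ with $2K(\eps_0)\eta\le\eps_0$.

\begin{proposition}\label{nospiral}
There is no admissible sequence of spirals of size one.
\end{proposition}
\begin{proof}
Suppose there is one, with its point $x$ at the origin and with graph $G$. The lifts of a sheet are single-valued, so the limit of the interior of $G$ does not lie on a sheet. Let $C_n$ be the component of $\{\ell\ge\lambda_0\}\cap\{1\le|z|\le2\}$ in $\Sigma_n$ which contains the middle part of $G$. By Lemma~\ref{chordarc} it has bounded diameter and is admissible.

For all but finitely many $r\in[1.2,1.8]$, the sphere $\partial B(0,r)$ contains a closed curve $w_r$ which misses $C_n$ and is $C\eps_0$-close to a great circle. If a plane of $\cP$ meets $B(0,2\eps_0)$, we take $w_r$ on a sheet over this plane. Otherwise this ball contains no thin point. We then apply Lemma~\ref{wall} to the loop at $x$, with $Y$ the side containing $C_n$, and take $w_r$ on the wall. As $w_r$ misses $G$, it is a graph over the equator of height at most $C\eps_0$.

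Follow the curve $G\cap\partial B(0,r)$ in $\Sigma_n$, in the direction in which its successive turns approach $w_r$. As long as it is a graph over the equator and lies in $C_n$, it stays between $w_r$ and its previous turn. So it stays within $C\eps_0$ of $G$. Apply (K1) at a point of the curve outside $G$, with a piece of $G$ as the second surface. This bounds the curvature on a disk whose size depends only on $b$ and $\lambda_0$. The disk does not cross $G$, so for small $\eps_0$ it is almost horizontal, and the curve continues as a graph. Since $\Sigma_n$ is compact, the curve cannot make infinitely many turns. It therefore reaches a point of $C_n$ with $\ell=\lambda_0$.

Do this for three radii which differ by at least $1/5$, and call the resulting points $x_1,x_2,x_3$. Join $x_i$ to $x_j$ as follows. Go back along the curve to $G$, then radially along $G$ at a longitude opposite to that of $x_k$, and then along the curve leading to $x_j$. This path misses $B(x_k,1/10)$. We have contradicted Proposition~\ref{notripod} with $\delta=1/10$.
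\end{proof}

\section{From local to global}

We can now remove the assumption of tameness.

\begin{proposition}\label{local}
There are $s_0,A>0$, depending only on $N$, with the following property. Let $\Sigma\subset N$ be a compact embedded planar minimal surface with $\partial\Sigma\ne\emptyset$. Then every tripod or spiral of size $\sigma\le s_0$ in $\Sigma$ has a point within intrinsic distance $A\sigma$ of $\partial\Sigma$.
\end{proposition}
\begin{proof}
Define the ratio of a tripod or spiral as its distance from $\partial\Sigma$ divided by its size. If the proposition fails, there are surfaces $\Sigma_n$ for which the supremum $A_n$ of the ratios, over all sizes at most $1/n$, exceeds $n$. This supremum is finite. Indeed, a configuration of ratio greater than one involves a geodesic loop, and in a fixed compact surface the lengths of such loops are bounded below.

Choose a configuration of ratio at least $3A_n/4$ and rescale so that it has size one. Put $G_n=\{x\mid d(x,\partial\Sigma_n)>A_n/2\}$. By the definition of $A_n$, this set contains no tripod or spiral of size at most $1/2$. So the sequence is Euclidean and tame, and the chosen configurations are admissible.

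By Proposition~\ref{nospiral} they are not spirals. So they are tripods, with $\delta_n\le1$ and $\ell(x_k)\le\eta\delta_n^2$. If $\delta_n\to0$, then $\ell(x_k)/\delta_n\to0$. Otherwise $\ell(x_k)\le\eta_0\delta$ for the constant $\delta=\frac12\lim\delta_n$. Both cases contradict Proposition~\ref{notripod}.
\end{proof}

\begin{proof}[Proof of Theorem A]
First we treat planar surfaces. Suppose $\Sigma_n\subset N$ are planar and $d(x_n,\partial\Sigma_n)\to\infty$. By Proposition~\ref{local} the sequence is tame, with $G_n=\{x\mid d(x,\partial\Sigma_n)>As_0\}$. If there is a thin point, Propositions~\ref{thin} and~\ref{pairs}(b) give a complete stable minimal surface in $N$. If not, consider the first half of a shortest path from $x_n$ to $\partial\Sigma_n$. Since $N$ is compact, it contains points $y_n,y_n'$ with $d(y_n,y_n')\to\infty$ and $|y_n-y_n'|\to0$. Now Proposition~\ref{pairs}(a) gives a complete stable minimal surface. Both cases are excluded, so the distance to the boundary of a planar surface is bounded by some $R_0=R_0(N)$.

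Let $\Sigma$ have genus $g$, and suppose $d(x,\partial\Sigma)>2(g+1)(R_0+2)$. Along a shortest path from $x$ to $\partial\Sigma$ we find $g+1$ disjoint balls of radius $R_0+2$ which miss $\partial\Sigma$. One of them is planar. It contains a smooth compact planar domain which contains the concentric ball of radius $R_0+1$. This contradicts the planar case.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let all balls of radius $r$ in $M$ be planar. For small $s$, a tripod of size at most $s$ lies in a compact planar domain, at distance at least $r/8$ from its boundary. The same holds for a spiral. Consider the balls of radius $r/4$ about its point and about a point of its graph. Either they lie in one ball of radius $r$, or they are disjoint and we join them by a thin band. By Proposition~\ref{local}, $M$ therefore contains no tripod or spiral of size at most $s$, once $s$ is small. So the constant sequence $\Sigma_n=G_n=M$ is tame.

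Every thick point $y$ of $\Sigma_\infty$ is regular. This is clear if $y_n$ stays in a compact subset of $M$. Otherwise we choose $y_n'$ among the later terms of the same sequence, with $d(y_n,y_n')\to\infty$, with $y_n'\to\pi(y)$ and with $\ell(y_n')$ bounded below. Then $y$ is regular by the first assertion of Proposition~\ref{pairs}.

Let $p\in\lim(M)$ be the limit of the divergent sequence $x_n$. If $x$ is thick, the construction just given and Proposition~\ref{pairs}(a) yield a complete stable minimal surface through $p$. If $x$ is thin, Propositions~\ref{thin} and~\ref{pairs}(d) yield complete stable minimal surfaces passing arbitrarily close to $p$. By (K2) a subsequence of these converges to one through $p$. All these surfaces consist of limits of divergent sequences, so they lie in the closed set $\lim(M)$. They have uniformly bounded curvature and, as $M$ is embedded, do not cross. Hence they form a minimal lamination.
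\end{proof}

\section{Appendix -- Proof of Lemma~\ref{plateau}}

\begin{proof}
{\it Truncation.} Fix a large $R$ and a small $\eps>0$. We first find a finite set $Z'\subset\partial\Omega$ with at most $C(1+r)^2$ points in each $B(0,r)$, where $C$ depends only on $s$. It will have the following property. Consider those components of
\[
\Sigma_n\cap\Big(\overline B(0,R)\setminus\bigcup_{z\in Z'}B(z,\eps)\Big)
\]
which contain a point of $C_n\cap\Omega$ at distance at least $\eps$ from $\partial\Omega$. Their union $Q_n$ misses $\partial\Sigma_n$ and lies within $\eps$ of $\Omega$.

Let $P=\{x_3=0\}$ be a boundary plane of $\Omega$, with $\Omega$ above it, and let $T$ be a sheet over $P$. Let $a_n\to\infty$ be less than half the depth of $C_n$ and of the lifts of $T\cap B(0,3R)$. Consider all graphs in $\Sigma_n$ of depth at least $a_n$ and height at most $\eps/4$ which are defined over $P\cap B(0,2R)$ minus finitely many disks. We require that the disks have total diameter at most $\eps/10$, and that their centres obey the above counting bound. The lifts of $T$ provide such graphs. Any two of them agree or are disjoint over the outer component of their common domain. So they are ordered by height, and since $\Sigma_n$ is compact there is a highest one, $T_n$. We put the limits of its centres into $Z'$. If $\Omega$ has an upper boundary plane, we treat it in the same way.

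The components in question cannot cross $T_n$, whose boundary lies outside the region considered. So they lie above $T_n$, and within $\eps$ of $\Omega$. Suppose $\ell$ is not bounded below on them. Lemma~\ref{chordarc} and the diagonal argument then give a thin point $y$, with $y_n\in Q_n$ and $d(y_n,C_n)\le a_n/2$. Its image lies in $\cP\cap\overline\Omega=\partial\Omega$, say in $P$. By Propositions~\ref{thin} and~\ref{pairs}(b), a path of length at most $\eps/10$ joins $y$ to a sheet. This path meets neither $T_n$ nor its holes, so the lifts of the sheet lie above $T_n$. The plane of the sheet does not meet $\Omega$, so it is $P$. This contradicts the choice of $T_n$. Hence $\ell$ is bounded below on $Q_n$, and by Lemma~\ref{chordarc} $Q_n$ misses $\partial\Sigma_n$.

Now let $R=R_n\to\infty$ and $\eps=\eps_n\to0$ slowly. We perturb the radii so that $Q_n$ is a compact surface with smooth boundary. By the counting bound, the sets $Z'$ converge to a discrete set $Z$. The boundary of $Q_n$ converges into $Z$. If $\gamma_n$ shrinks to a point of $\partial\Omega$, we add this point to $Z$.

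\smallskip
{\it Least area.} Among the sets $E$ of finite perimeter in the convex ball $B(0,2R_n)$, minimise
\[
F_X(E)=\mathrm{Per}(E;N_n\setminus Q_n)+\int_{Q_n}\big(|\chi_E^+-\chi_X|+|\chi_E^--\chi_X|\big).
\]
Here $\chi_E^\pm$ are the traces of the characteristic function on the two faces of $Q_n$. This is the Dirichlet problem for the perimeter in the manifold obtained by cutting along $Q_n$, and it has solutions by compactness and lower semicontinuity. Let $E$ be a solution of least volume. Let $\Gamma_n$ be the support of the measure whose mass is $F_X(E)$, and put
\[
V_n=(X\cap Q_n)\cup(\mathrm{int}\,E\setminus Q_n).
\]
Away from $Q_n$, the set $\Gamma_n$ is a smooth area minimising surface. The faces of $Q_n$ are minimal. By the strong maximum principle \cite{SW}, near a point of $Q_n\setminus(\gamma_n\cup\partial Q_n)$ the set $\Gamma_n$ is empty or coincides with $Q_n$. In the second case it minimises area on one side. So $\Gamma_n$ is a stable embedded minimal surface away from $\gamma_n\cup\partial Q_n$. Off $\Gamma_n\cup\gamma_n\cup\partial Q_n$ the function $\chi_E$ is locally constant and agrees with $\chi_X$ along $Q_n$. This proves (ii).

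For disjoint sides $X_1,X_2$ and any sets $E_1,E_2$ we have
\[
F_{X_1}(E_1\setminus E_2)+F_{X_2}(E_2\setminus E_1)\le F_{X_1}(E_1)+F_{X_2}(E_2).
\]
For the perimeters this is standard, and for the traces it holds pointwise. So if $E_1$ and $E_2$ are solutions, then so are $E_1\setminus E_2$ and $E_2\setminus E_1$. Solutions of least volume are therefore disjoint, which proves (iii).

Finally, $\Gamma_n$ lies within $o(1)$ of the convex hull of $Q_n$, so its limit lies in $\overline\Omega$. By (K2) the limit consists of stable leaves, whose boundary points lie over $Z$ or $\lim\gamma_n$. By the maximum principle a leaf which meets $\Omega$ lies in $\Omega$. By the last assertion of Lemma~\ref{cone} such a leaf has no boundary point over $Z$. This proves (i).
\end{proof}

\begin{thebibliography}{99}
\bibitem{CS} H.~I. Choi and R.~Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. \textbf{81} (1985), 387--394.
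\bibitem{CD} T.~H. Colding and C.~De Lellis, \emph{Singular limit laminations, Morse index, and positive scalar curvature}, Topology \textbf{44} (2005), 25--45.
\bibitem{CM4} T.~H. Colding and W.~P. Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold IV; Locally simply connected}, Ann. of Math. \textbf{160} (2004), 573--615.
\bibitem{CMCY} T.~H. Colding and W.~P. Minicozzi II, \emph{The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. \textbf{167} (2008), 211--243.
\bibitem{CM5} T.~H. Colding and W.~P. Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold V; Fixed genus}, Ann. of Math. \textbf{181} (2015), 1--153.
\bibitem{FCS} D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.
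\bibitem{HKS} L.~Hauswirth, M.~Kilian and M.~U. Schmidt, \emph{On mean-convex Alexandrov embedded surfaces in the 3-sphere}, Math. Z. \textbf{281} (2015), 483--499.
\bibitem{MP} W.~H. Meeks III and J.~P\'erez, \emph{Finite topology minimal surfaces in homogeneous three-manifolds}, Adv. Math. \textbf{312} (2017), 185--197.
\bibitem{MPR1} W.~H. Meeks III, J.~P\'erez and A.~Ros, \emph{Properly embedded minimal planar domains}, Ann. of Math. \textbf{181} (2015), 473--546.
\bibitem{MPR2} W.~H. Meeks III, J.~P\'erez and A.~Ros, \emph{Local removable singularity theorems for minimal laminations}, J. Differential Geom. \textbf{103} (2016), 319--362.
\bibitem{MPR3} W.~H. Meeks III, J.~P\'erez and A.~Ros, \emph{The local picture theorem on the scale of topology}, J. Differential Geom. \textbf{109} (2018), 509--565.
\bibitem{MPR4} W.~H. Meeks III, J.~P\'erez and A.~Ros, \emph{The embedded Calabi--Yau conjecture for finite genus}, Duke Math. J. \textbf{170} (2021), 2891--2956.
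\bibitem{MR} W.~H. Meeks III and H.~Rosenberg, \emph{The minimal lamination closure theorem}, Duke Math. J. \textbf{133} (2006), 467--497.
\bibitem{MT} W.~H. Meeks III and G.~Tinaglia, \emph{Curvature estimates for constant mean curvature surfaces}, Duke Math. J. \textbf{168} (2019), 3057--3102.
\bibitem{MY} W.~H. Meeks III and S.-T. Yau, \emph{The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. \textbf{179} (1982), 151--168.
\bibitem{Sch} R.~Schoen, \emph{Estimates for stable minimal surfaces in three-dimensional manifolds}, Seminar on Minimal Submanifolds, Ann. of Math. Stud. \textbf{103}, Princeton, 1983, 111--126.
\bibitem{SW} B.~Solomon and B.~White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. \textbf{38} (1989), 683--691.
\bibitem{Xu} S.~Xu, \emph{Local estimate on convexity radius and decay of injectivity radius in a Riemannian manifold}, Commun. Contemp. Math. \textbf{20} (2018), 1750060.
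\end{thebibliography}

\end{document}
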